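\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\title{Bifurcation sets whose complements are not aspherical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\PConf}{\operatorname{PConf}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\ve}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
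\newtheorem{example}[theorem]{Example}

\begin{document}
\maketitle

\begin{abstract}
Lyashko and Looijenga proved that the complement of the bifurcation set of a simple singularity is a $K(\pi,1)$. We show that this fails for every unimodal singularity, for every non-simple Brieskorn--Pham singularity, and for every non-simple singularity attached to a type $A$ higher zigzag algebra. In all these cases the fundamental group is not even of type $FP_{\mu-2}$. As a consequence, a hypersurface singularity is simple if and only if the complement of its bifurcation set is locally aspherical at every point. The proof uses nested periodic Coxeter elements, which resemble those in Grant's work on higher zigzag algebras.
\end{abstract}

\tableofcontents

\setlength{\parindent}{0pt}
\setlength{\parskip}{1em plus 0.5ex minus 0.2ex}

\section{Introduction}
\subsection{Motivation}

Let $f$ be a holomorphic function germ with an isolated critical point of Milnor number $\mu$. A general member of a versal unfolding of $f$ has $\mu$ distinct critical values. The remaining members form the \emph{bifurcation set}, or bifurcation diagram of functions, which is the union of the caustic and the Maxwell set. We write $Y_f$ for its complement in a small ball, so $Y_f$ is the space of Morsifications of $f$.

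If $f$ is simple then, by a theorem of Lyashko and Looijenga \cite{lya,loo}, taking critical values identifies $Y_f$ up to homotopy with a finite covering of a configuration space. So $Y_f$ is a $K(\pi,1)$ for a subgroup of finite index in the braid group $\Br_\mu$. It is an old problem to decide how much of the topology of simple singularities survives for more complicated ones \cite{bri,arn}. Here we answer the following question: is $Y_f$ always a $K(\pi,1)$?

There was some reason to hope so. Jaworski \cite{jaw} extended the covering theorem to simple elliptic singularities, and Hertling and Roucairol \cite{hr} refined his result. These authors work with global families in which the modulus takes all possible values, and in these families the complement of the bifurcation set is aspherical. For a non-simple germ the covering property is lost, and Vassiliev \cite{vas} has asked for explicit obstructions to it. But the loss of the covering property says nothing by itself about higher homotopy groups. L\"onne \cite{lon1} computed the image of $\pi_1(Y_f)$ in $\Br_\mu$ for Brieskorn--Pham singularities. We know of no earlier result which decides whether $Y_f$ is aspherical for any non-simple germ.

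Our question should be distinguished from the $K(\pi,1)$ problem for the \emph{discriminant}, which parametrizes the functions having $0$ as a critical value. See \cite{dp} for that problem, and \cite{kno,chqy2} for counterexamples among complete intersections. We prove nothing about discriminants here.

Our approach has a parallel in representation theory. Grant \cite{gra} studies spherical twists for higher zigzag algebras of type $A$ using three facts. These algebras contain nested copies of smaller algebras of the same kind. Each copy is periodic, in the sense that a suitable product of its Coxeter elements acts as a shift, up to an automorphism. Finally, relations found in a small copy lift to the large algebra. We use a similar pattern for vanishing cycles, where it produces large tori in $\pi_1(Y_f)$. We then show that there are too many of these tori to fit in a finite complex. It is enough to work with lattices, so no derived categories appear in the proofs.

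\subsection{An example}

Writing $x_1^6+x_2^6$ in terms of $x=x_1+x_2$ and $y=x_1x_2$ gives
\[ f=x^6-6x^4y+9x^2y^2-2y^3, \]
a simple elliptic singularity with $\mu=10$. Its vanishing cycles can be arranged like the vertices of the quiver of the higher zigzag algebra $Z^2_4$:
\[
\begin{matrix}
&&&\circ\\
&&\circ&&\bullet\\
&\circ&&\bullet&&\bullet\\
\circ&&\bullet&&\bullet&&\bullet
\end{matrix}
\]
If we replace each $x_i^6$ by $x_i^6-\ve x_i^5$, we get a function with only two critical values. It has a $D_6$ point, corresponding to the black triangle, and an $A_4$ point, corresponding to the white side.

Now separate the critical values a little, so that they form a cluster of six and a cluster of four. Inside the clusters we choose $5+3$ nested discs, including one disc around each whole cluster. Each disc has a periodic Coxeter element, and some power of the full twist in each disc is realized by a loop in $Y_f$. These loops commute, so we have a copy of $\Z^8$ in $\pi_1(Y_f)$. We will see that its homology class remembers, up to finite ambiguity, the distinguished basis of vanishing cycles with which we started.

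Next move $f$ around a loop in its family of simple elliptic singularities. We will see that $\pi_1(Y_f)$ does not change along the way, so we can take our copy of $\Z^8$ with us. But the distinguished basis comes back changed by the monodromy of a family of elliptic curves, and infinitely many bases arise like this. So a subgroup of finite index in $\pi_1(Y_f)$ has infinite-dimensional $H_8$. As $Y_f$ has the homotopy type of a finite complex, it cannot be aspherical.

\subsection{Summary of results}

Let $P_f$ be the subgroup of $\pi_1(Y_f)$ consisting of loops which permute the critical values trivially. It has finite index. We say that $f$ is \emph{of infinite type} if
\[ \dim_\Q H_{\mu-2}(P_f;\Q)=\infty . \]
In this case $\pi_1(Y_f)$ is not of type $FP_{\mu-2}$, and $Y_f$ is not a $K(\pi,1)$.

Our first result answers the question completely for Brieskorn--Pham singularities and their semi-quasihomogeneous deformations. It applies in particular to all ordinary multiple points.

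\begin{thma}[Theorem \ref{thm:bp}]
Let $a_1,\ldots,a_n\geq3$ and let $f$ be semi-quasihomogeneous with the same weights as $x_1^{a_1}+\cdots+x_n^{a_n}$. Then $f$ is either simple or of infinite type. So $Y_f$ is a $K(\pi,1)$ if and only if $f$ is simple.
\end{thma}

Next, let $f^d_s$ denote the power sum $x_1^{d+s}+\cdots+x_d^{d+s}$, regarded as a function of the elementary symmetric polynomials. Di Dedda \cite{dd} related these singularities to Iyama's higher Auslander algebras of type $A$, from which the higher zigzag algebras $Z^d_s$ are built. The example above is $f^2_4$.

\begin{thmb}[Theorem \ref{thm:typea}]
If $d\geq2$, $s\geq3$, and $(d,s)\neq(2,3)$, then $f^d_s$ is of infinite type. Otherwise it is simple.
\end{thmb}

We then turn to the singularities which come directly after the simple ones in Arnold's classification. No genericity assumption is needed.

\begin{thmc}[Theorem \ref{thm:unimodal}]
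Every unimodal singularity is of infinite type.
\end{thmc}

This leads to a characterization of the $ADE$ singularities among all isolated hypersurface singularities.

\begin{thmd}[Theorem \ref{thm:local}]
A singularity is simple if and only if, at every point of the base of its versal unfolding, the local complement of the bifurcation set is a $K(\pi,1)$.
\end{thmd}

We expect that $Y_f$ itself is never aspherical when $f$ is not simple, but we do not prove this in general.

Several of our tools have a history. Groups with infinite-dimensional homology arising from fibres of maps go back to Stallings \cite{sta}, and appear in complex geometry in \cite{dps}. Recent non-asphericity results for strata of differentials can be found in \cite{chqy1,chqy2}. Infinite families of homology classes built from twists were used for Torelli groups in \cite{bbm}. The tori and cells of Section \ref{ss:tori} are standard in the study of configuration spaces \cite{fn,sin}. Finally, in Theorem \ref{thm:constant} we prove that $\pi_1(Y_f)$ is constant in semi-quasihomogeneous families, using an argument in the style of Zariski's equisingularity \cite{zar}. L\"onne \cite{lon2} studied the corresponding question for discriminants of plane curve singularities.

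\section{Definitions and examples}

A \emph{singularity} is a holomorphic germ $f:(\C^n,0)\to(\C,0)$ with an isolated critical point. Two singularities are \emph{stably equivalent} if they agree after adding squares of new variables and changing coordinates. Our general references are \cite{agv,ebe}.

Paths are composed from left to right. We write $\Conf_\mu$ and $\PConf_\mu$ for the spaces of unordered and ordered configurations of $\mu$ distinct points in $\C$. Both are aspherical.

\subsection{Definitions and basic facts}

An unfolding $(F_b)_{b\in B}$ of $f=F_0$ is \emph{versal} if $1$ and the derivatives $\partial F/\partial b_j$ at $b=0$ span the Milnor algebra of $f$. Any unfolding can be made versal by adding parameters. We always restrict $F_b$ to a Milnor ball for $f$, and take $B$ to be a sufficiently small ball. Then $F_b$ has $\mu$ critical points, counted with multiplicity, and $1$ and the $\partial F/\partial b_j$ span the direct sum of their Milnor algebras. This last fact is known as \emph{openness of versality}.

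Let $p_b(t)$ be the monic polynomial of degree $\mu$ whose roots are the critical values of $F_b$, counted with multiplicity. It depends holomorphically on $b$.

\begin{definition}
The \emph{bifurcation set} is $\Sigma=\{b\in B: p_b\text{ has a multiple root}\}$. We write $Y_f=B\setminus\Sigma$, and $L:Y_f\to\Conf_\mu$ for the map sending $b$ to the set of roots of $p_b$.
\end{definition}

The space $Y_f$ is connected and has the homotopy type of a finite complex. Shrinking $B$ gives a homotopy equivalence, by the local conic structure of analytic sets. Every versal unfolding is induced from a minimal one by a submersion, up to changing coordinates and adding a function of $b$. So, up to homotopy, $Y_f$ and $L$ depend only on the stable equivalence class of $f$.

\begin{theorem}[Lyashko, Looijenga \cite{lya,loo}]\label{thm:ll}
Let $f$ be simple, and unfold its normal form by a monomial basis of its Milnor algebra, including $1$. Then $b\mapsto p_b$ is a finite weighted homogeneous map $\C^\mu\to\C^\mu$, and is a covering over the polynomials with distinct roots. In particular, $Y_f$ is a $K(\pi,1)$, and $L$ embeds $\pi_1(Y_f)$ as a subgroup of finite index in $\Br_\mu$.
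\end{theorem}

Give the variable $x_i$ a positive integer weight $w_i$. A singularity is \emph{semi-quasihomogeneous} of type $(w_1,\ldots,w_n;N)$ if all its monomials have weight at least $N$ and its part of weight $N$, called the \emph{principal part}, has an isolated critical point. Its Milnor number depends only on the type, and its monodromy has finite order.

The \emph{simple elliptic} singularities are those stably equivalent to a singularity of type $(1,1,1;3)$, $(1,1;4)$, or $(1,2;6)$. They have $\mu=8$, $9$, or $10$, and one modulus. They are characterized by having a degenerate semidefinite intersection form when the number of variables is odd. Every non-simple singularity deforms to a simple elliptic one \cite{sai}, so every singularity with $\mu\leq7$ is simple.

\subsection{Distinguished bases and Coxeter elements}\label{ss:bases}

Let $H_f$ be the Milnor lattice of $f$ and let $h$ be its monodromy. Fix a small $\eta>0$ and take $B$ so small that all critical values have modulus less than $\eta/2$. The fibres $F_b^{-1}(i\eta)$ form a trivial bundle over $B$, so we identify all their reduced middle homology groups with $H_f$. Let $\D_f$ be the set of distinguished bases of $H_f$, where each basis vector is only considered up to sign.

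Let $R\subset\Conf_\mu$ be the set of configurations which lie on a horizontal line. It is a closed contractible submanifold of real codimension $\mu-1$, and we identify $\Br_\mu$ with the fundamental group of $\Conf_\mu$ based at $R$. A \emph{frame} of a configuration is a homotopy class of paths from it to $R$. The braid group acts simply transitively on the frames of a configuration, by concatenation.

A configuration in $R$ has a standard distinguished system of paths, which go vertically upwards and are numbered from left to right. Dragging this system back along a frame, we see that a point $y\in Y_f$ and a frame $\alpha$ of $L(y)$ determine a distinguished basis $\delta(y,\alpha)\in\D_f$. They also determine a homomorphism
\[ L_\alpha:\pi_1(Y_f,y)\to\Br_\mu,\qquad \gamma\mapsto\alpha^{-1}L(\gamma)\alpha . \]

For an interval $I\subseteq[1,\mu]$, let $\tau_I\in\Br_\mu$ be the full twist of the strands in $I$. We write $\tau=\tau_{[1,\mu]}$, which is central. We need the following facts from Picard--Lefschetz theory \cite[Sections 1--3]{ebe}.
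\begin{enumerate}[(i)]
\item The basis $\delta(y,\alpha)$ is a locally constant function of $(y,\alpha)$.
\item There is a right action of $\Br_\mu$ on $\D_f$ such that $\delta(y,\alpha\beta)=\delta(y,\alpha)\beta$.
\item Let $c_I$ be the \emph{Coxeter element} of $I$, that is, the ordered product of the Picard--Lefschetz transformations of the basis vectors indexed by $I$. Then $\tau_I$ acts by applying $c_I^{\pm1}$ to these vectors and fixing the others, where the sign depends only on conventions. In particular, $\tau$ acts as $h^{\pm1}$.
\end{enumerate}
All of this is compatible with stable equivalence.

\begin{remark}
Suppose the Seifert matrix of $f$ is the Cartan matrix $S$ of an acyclic algebra. Then $S+S^T$ is the Cartan matrix of its twisted trivial extension, and is also the symmetric intersection form, up to sign. Spherical twists act on the Grothendieck group as Picard--Lefschetz reflections. This is the dictionary between our setting and that of \cite{gra}.
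\end{remark}

\subsection{Twistable bases}

By (i) and (ii), the image of $L_\alpha$ fixes $\delta(y,\alpha)$. By (iii), a nonzero power of $\tau_I$ fixes a basis precisely when $c_I$ has finite order on the span of the vectors indexed by $I$. We are interested in bases having as many nested periodic intervals as possible, and for which the resulting braids come from commuting loops in $Y_f$.

A \emph{bracketing} of $[1,\mu]$ is a maximal set $\I$ of intervals, each with at least two elements, such that any two are nested or disjoint. It has $\mu-1$ members, which include $[1,\mu]$ if $\mu\geq2$. Each $I\in\I$ is the disjoint union of a left part $I^-$ and a right part $I^+$, each of which is either a singleton or a member of $\I$.

\begin{definition}
A basis $\delta\in\D_f$ is \emph{twistable} if there exist a pair $(y,\alpha)$ with $\delta(y,\alpha)=\delta$, a bracketing $\I$, and pairwise commuting elements $z_I\in\pi_1(Y_f,y)$, for $I\in\I$, such that $L_\alpha(z_I)$ is a nonzero power of $\tau_I$.

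It is \emph{weakly twistable} if this holds with $I$ ranging only over $\I\setminus\{[1,\mu]\}$.
\end{definition}

We can move $y$ along any path in $Y_f$, taking $\alpha$ and the $z_I$ with us. So these notions do not depend on the size of $B$ or on the unfolding, and are preserved by stable equivalence.

\begin{example}\label{eg:simple}
If $f$ is simple then every basis $\delta(y,\alpha)$ is twistable, by Theorem \ref{thm:ll}.
\end{example}

\begin{example}\label{eg:qh}
If $f$ is weighted homogeneous of degree $N$, then every weakly twistable basis is twistable. To see this, take a versal unfolding $f+\sum b_mm$ by monomials, and let $\zeta\in S^1$ multiply $b_m$ by $\zeta^{N-w(m)}$, where $w(m)$ is the weight of $m$. This action preserves $B$ and multiplies the critical values by $\zeta^N$. The orbit of $y$ is a loop mapping to $\tau^N$, and an orbit of a circle action is always central in the fundamental group.
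\end{example}

\section{Homology classes from nested twists}

In this section we show that weakly twistable bases give independent homology classes. Then we explain how to build such bases from those of smaller singularities.

\subsection{Standard tori}\label{ss:tori}

Let $\I$ be a bracketing of $[1,\mu]$. For $u=(u_I)\in(S^1)^\I$, define
\[ t_j(u)=\sum_{I\in\I,\ j\in I^+}10^{|I|}u_I \qquad (1\leq j\leq\mu). \]
If $j\in I^-$ and $k\in I^+$ then
\begin{equation}\label{eq:estimate}
 \left|t_k(u)-t_j(u)-10^{|I|}u_I\right|<\tfrac29\cdot10^{|I|},
\end{equation}
so the points $t_j(u)$ are distinct. We call the resulting map $\Theta_\I:(S^1)^\I\to\PConf_\mu$ a \emph{standard torus}.

The preimage of $R$ in $\PConf_\mu$ has one component $R^\sigma$ for each permutation $\sigma$. Let $R^{\mathrm{id}}$ be the component on which the labels increase from left to right.

\begin{lemma}\label{lem:torus}
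The map $\Theta_\I$ meets $R^{\mathrm{id}}$ only at $u=(1,\ldots,1)$, and does so transversally. Its fundamental group has a basis which maps to the twists $\tau_I$, for $I\in\I$.
\end{lemma}
\begin{proof}
The functions $t_{\min I^+}-t_{\min I}$, for $I\in\I$, together with $t_1$, form a linear coordinate system on $\C^\mu$ defined over the reals. A configuration is horizontal exactly when these $\mu-1$ differences are real. On $\Theta_\I(u)$ they take the values $10^{|I|}u_I$. This gives transversality, and shows that $\Theta_\I(u)\in R^{\mathrm{id}}$ forces every $u_I$ to be $1$. The converse follows from \eqref{eq:estimate}.

Now consider the loop which rotates all the $u_J$ with $J\subseteq I$ at the same time. It rotates the points indexed by $I$ rigidly about $t_{\min I}$. The other points stay fixed, and by \eqref{eq:estimate} they lie outside the disc which is swept out. So this loop maps to $\tau_I$. These loops differ from the coordinate circles by a unitriangular matrix, so they form a basis.
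\end{proof}

\subsection{An obstruction to finiteness}

\begin{proposition}\label{prop:infinite}
If the weakly twistable bases of $f$ meet infinitely many $\langle h\rangle$-orbits in $\D_f$, then $f$ is of infinite type.
\end{proposition}
\begin{proof}
Let $\mathcal O=\D_f/\langle h\rangle$. This is a right $\Br_\mu$-set on which $\tau$ acts trivially. Let $E_0\to\Conf_\mu$ be the associated covering. Its points are triples $(C,\alpha,o)$, where $\alpha$ is a frame of the configuration $C$ and $o\in\mathcal O$, modulo the relations $(C,\alpha,o)=(C,\alpha\beta,o\beta)$. By (i) and (ii) of Section \ref{ss:bases}, the formula $y\mapsto(L(y),\alpha,[\delta(y,\alpha)])$ defines a lift of $L$ to $E_0$.

Let $E$ be the pullback of $E_0$ to $\PConf_\mu$, and let $\widehat Y$ be a component of the pullback of $Y_f$. Then $\pi_1(\widehat Y)=P_f$ and we have a map $\widehat Y\to E$. The components of $E$ are aspherical, so this map factors up to homotopy through the classifying space of $P_f$. As $\tau$ acts trivially on $\mathcal O$, the action of $S^1$ by rotations lifts to $E$. Taking the product with the fundamental class of $S^1$ therefore gives a linear map
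\[ \Phi:H_{\mu-2}(P_f;\Q)\to H_{\mu-1}(E;\Q). \]

The preimage of $R$ in $E$ is the union of a locally finite family of disjoint closed submanifolds $R^\sigma_o$, indexed by permutations $\sigma$ and elements $o\in\mathcal O$. Each is contractible and has codimension $\mu-1$, so after choosing a coorientation it has an intersection number with any class in $H_{\mu-1}(E;\Q)$. A cycle has compact support, so it meets only finitely many $R^\sigma_o$. If the image of $\Phi$ were finite-dimensional, it would thus pair trivially with all but finitely many of them. So it is enough to prove the following claim: if $o$ is the orbit of a weakly twistable basis, then the image of $\Phi$ pairs nontrivially with $R^\sigma_o$ for some $\sigma$.

Let $y$, $\alpha$, $\I$, and $z_I$ be data showing that the basis is weakly twistable, and lift $y$ to $\widehat Y$. The lift of $\alpha$ to $E$ ends in some $R^\sigma_o$. The $z_I$ map to pure braids, so they define a homomorphism $\Z^{\mu-2}\to P_f$, and hence a class $x\in H_{\mu-2}(P_f;\Q)$. As the components of $E$ are aspherical, $\Phi(x)$ is represented by any map from a $(\mu-1)$-torus to $E$, based in $R^\sigma_o$, whose coordinate circles represent the braids $L_\alpha(z_I)$ and $\tau$.

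By Lemma \ref{lem:torus} we can take this map to be a lift of a finite covering of $\Theta_\I$, with the points relabelled by $\sigma$. It meets $R^\sigma_o$ at its base point. Every intersection with $R^\sigma_o$ lies over the unique intersection of the relabelled standard torus with $R^\sigma$. So all these intersections are transversal and have the same sign, and the claim follows.
\end{proof}

\begin{remark}
The map $\Phi$ factors through the homology of the image of $P_f$ in $\Br_\mu$. So, under the same hypothesis, the braid monodromy group of $f$ in the sense of \cite{lon1} is not of type $FP_{\mu-2}$ either.
\end{remark}

\subsection{A lifting theorem}

\begin{definition}
We say that $f$ \emph{splits into} $g_1,\ldots,g_k$ if some member $F_b$ of a versal unfolding of $f$ has exactly two critical values, and its germs at its critical points are equivalent to $g_1,\ldots,g_k$, up to adding constants. We number these so that $g_1,\ldots,g_l$ have one critical value $v_1$ and the rest have the other, $v_2$.
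\end{definition}

The following result plays the role that the lifting theorem for spherical twists plays in \cite{gra}.

\begin{theorem}\label{thm:lifting}
Suppose that $f$ splits into $g_1,\ldots,g_k$. Then there is an isomorphism of abelian groups $\bigoplus H_{g_j}\cong H_f$ under which every concatenation of twistable bases of $g_1,\ldots,g_k$ is a weakly twistable basis of $f$. If $f$ is weighted homogeneous then this basis is twistable.
\end{theorem}
\begin{proof}
We may assume that one of the parameters of $F$ adds a constant. Choose minimal versal unfoldings $(G_{j,b_j})_{b_j\in B_j}$ of the $g_j$. For $b'$ near $b$, the function $F_{b'}$ is equivalent near the $j$th critical point to $G_{j,b_j}+a_j$, where $b_j$ and $a_j\in\C$ depend holomorphically on $b'$. By openness of versality, the map $b'\mapsto(b_j,a_j)_j$ is a submersion. Choose a local section of it.

Take standard tori $\Theta_1$ and $\Theta_2$ for any bracketings of $l$ and $k-l$ points. Scale and translate them so that their configurations lie in small discs around $v_1$ and $v_2$, and let $(a_1,\ldots,a_k)$ range over $\Theta_1\times\Theta_2$. Then shrink the $B_j$ so that the critical values of $G_{j,b_j}+a_j$ lie in a disc $D_j$ centred at $a_j$, with the $D_j$ very small compared with the distances between their centres. Our section restricts to a map
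\[ Y_{g_1}\times\cdots\times Y_{g_k}\times\Theta_1\times\Theta_2\to Y_f . \]

Suppose that $(y_j,\alpha_j)$, with bracketing $\I_j$, gives a twistable basis of $g_j$. Let $y\in Y_f$ be the image of the $y_j$ together with the base points of the two tori. We define a frame $\alpha$ of $L(y)$ in two stages. First we follow $\alpha_j$ inside each $D_j$, ending on its horizontal diameter. Then we translate the two groups of discs, in a way fixed in advance, until they lie on one horizontal line with the first group on the left.

The resulting distinguished system consists of $k$ fixed paths leaving the discs $D_j$, each continued inside its disc by the system given by $\alpha_j$. Transport along the fixed paths gives maps $H_{g_j}\to H_f$ which do not depend on $(y_j,\alpha_j)$. Under these maps, $\delta(y,\alpha)$ is the concatenation of the $\delta(y_j,\alpha_j)$. In particular, their sum is an isomorphism.

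Let $J_1,\ldots,J_k$ be the consecutive blocks of $[1,\mu]$ corresponding to the $g_j$. We get a bracketing $\I$ by taking the members of the $\I_j$ inside these blocks, the unions of blocks prescribed by the bracketings for $\Theta_1$ and $\Theta_2$, and $[1,\mu]$ itself. The given commuting elements of the groups $\pi_1(Y_{g_j})$, together with $\pi_1(\Theta_1\times\Theta_2)$, generate an abelian subgroup $A$ of $\pi_1(Y_f,y)$.

The group $L_\alpha(A)$ contains a nonzero power of $\tau_I$ for each $I\in\I_j$, and so contains a nonzero power of each $\tau_{J_j}$. If $K$ is one of the prescribed unions of blocks, then the corresponding loop from Lemma \ref{lem:torus} rotates the centres of the discs while only translating their contents. So it maps to
\[ \tau_K\prod_{J_j\subseteq K}\tau_{J_j}^{-1}. \]
Hence $L_\alpha(A)$ contains a nonzero power of $\tau_K$ as well, and $\delta(y,\alpha)$ is weakly twistable. The last statement follows from Example \ref{eg:qh}.
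\end{proof}

\section{Families of semi-quasihomogeneous singularities}

In general, only special members of a family of singularities will split. We want to move twistable bases from these members to all the others, so we need to know that the fundamental group of $Y_f$ does not change.

We first give a criterion for the local fundamental group of a hypersurface complement to be constant. We then find a two-parameter perturbation of $f$ to which the criterion applies.

Throughout this section we fix a type $(w_1,\ldots,w_n;N)$ with $2w_j<N$ for all $j$.

\subsection{Local fundamental groups}

We use the Zariski--van Kampen theorem in the following form.

\begin{lemma}\label{lem:zvk}
Let $q(u)$ be a monic polynomial whose coefficients are bounded holomorphic functions on a ball or polydisc $U$. Suppose that the zero set $\Delta\subset U$ of its discriminant is a proper subset, and let $X(U)=(\C\times U)\setminus\{q=0\}$. Then the fundamental group of the fibre over a point $b\notin\Delta$ surjects onto $\pi_1(X(U))$. The kernel is normally generated by the elements $\gamma^{-1}\beta(\gamma)$, where $\gamma$ is a loop in the fibre and $\beta\in\pi_1(U\setminus\Delta,b)$ acts by braid monodromy.
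\end{lemma}
\begin{proof}
Over $U\setminus\Delta$ we have a fibre bundle, with a section given by a large constant value of $u$. So its fundamental group is a semidirect product. Putting back the part over $\Delta$ kills the meridians of the components of $\C\times\Delta$. These can be taken inside the section, where they normally generate $\pi_1(U\setminus\Delta)$.
\end{proof}

\begin{lemma}\label{lem:equi}
Let $\Sigma$ be a reduced hypersurface germ at the origin of $\C\times\C\times\C^m$, with coordinates $(u,\lambda,v)$, and let $W\subseteq\C^m$ be a linear subspace. Suppose that, near the origin and for $v\in W$:
\begin{enumerate}[(a)]
\item $(u,0,v)\in\Sigma$ if and only if $u=0$;
\item if $\lambda\neq0$ then the line $\C\times\{(\lambda,v)\}$ meets $\Sigma$ only at smooth points, and transversally.
\end{enumerate}
Then, for small $v\in W$, the inclusion of the local complement of $\Sigma$ at $(0,0,v)$ in its local complement at the origin is an isomorphism on fundamental groups.
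\end{lemma}
\begin{proof}
By (a), $\Sigma$ is defined by a reduced Weierstrass polynomial $q(u)$ over a small ball $U$ in the variables $(\lambda,v)$. In the notation of Lemma \ref{lem:zvk}, the local complement at the origin is homotopy equivalent to $X(U)$. By (a) again, the local complement at $(0,0,v)$ is homotopy equivalent to $X(U')$, where $U'$ is a small ball around $(0,v)$. So by Lemma \ref{lem:zvk} it is enough to show that
\[ \pi_1(U'\setminus\Delta)\to\pi_1(U\setminus\Delta) \]
is surjective. We may assume that $\Delta$ contains the origin.

By (b), the points of $\Delta$ with $v\in W$ all have $\lambda=0$. So there is a polydisc $D\times D^m\subset U$ on which $\Delta$ is defined by a reduced Weierstrass polynomial in $\lambda$. This polydisc contains a smaller ball, so the fundamental group of its complement of $\Delta$ surjects onto $\pi_1(U\setminus\Delta)$. By Lemma \ref{lem:zvk}, the same is then true of $(D\times\{v'\})\setminus\Delta$ for general $v'\in D^m$.

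Now let $v\in W\cap D^m$, and choose such a $v'$ very close to $v$. Then all points of $\Delta$ in $D\times\{v'\}$ lie in a small disc $D'\times\{v'\}$ contained in $U'$. The inclusion $(D'\times\{v'\})\setminus\Delta\subset(D\times\{v'\})\setminus\Delta$ is a homotopy equivalence, and the result follows.
\end{proof}

\subsection{Generic perturbations of lower weight}

Let $g$ be a weighted homogeneous singularity of our fixed type, and let $V$ be the span of the monomials of weight less than $N$. For $G\in V$, the critical scheme of $g+G$ in $\C^n$ is finite of length $\mu$. We write $\lambda^wx=(\lambda^{w_1}x_1,\ldots,\lambda^{w_n}x_n)$ and
\[ G_\lambda(x)=\lambda^NG(\lambda^{-w}x). \]
This is polynomial in $\lambda$, and $G_0=0$.

\begin{lemma}\label{lem:four}
If $Z$ is a subscheme of length at most $4$ of the critical scheme of $g+G$, then $V$ surjects onto the ring of functions on $Z$.
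\end{lemma}
\begin{proof}
As $2w_j<N$, the space $V$ contains all polynomials of degree at most $2$. The dimension of the image of the polynomials of degree at most $r$ increases strictly with $r$ until it reaches the length of $Z$. For $r=1$ it is at least $3$ unless $Z$ lies on a line. So we are done unless $Z$ has length $4$ and lies on a line.

In this case, suppose that some coordinate $x_j$ which is nonconstant on the line has $3w_j<N$. Then $1,x_j,x_j^2,x_j^3\in V$ span the functions on $Z$. If there is no such coordinate then each partial derivative of $g+G$, having weight less than $N$, has degree at most $2$ on the line. It vanishes on $Z$, so it vanishes on the whole line. This contradicts the finiteness of the critical scheme.
\end{proof}

Consider a function whose critical scheme has length $\mu$ and which has exactly $\mu-1$ distinct critical values. The part $Z$ of its critical scheme lying over the repeated value has length $2$, and consists of either an $A_2$ point or two $A_1$ points. In a versal family, $\Sigma$ is smooth at such a function. Its equation is either the coefficient $a$ in $x^3+ax$ or the difference of the two critical values. In both cases its tangent space consists of the velocities which are constant on $Z$.

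We say that a family of functions depending on a parameter $u$ is \emph{good} at $u$ if the corresponding function has $\mu$ distinct critical values, or if it has $\mu-1$ and its derivative with respect to $u$ is nonconstant on $Z$. This is an open condition, and it is unaffected by rescaling the variables, the function, or the parameter.

\begin{lemma}\label{lem:generic}
There are a linear form $\ell$ and a polynomial $G\in V$ such that $g+\ell$ has $\mu$ distinct critical values and the family $g+G+\ell_u$ is good at every $u\in\C$.
\end{lemma}
\begin{proof}
The gradient map of $g$ is finite of degree $\mu$, so $g+\ell$ has $\mu$ distinct critical points for general $\ell$. The derivative of a critical value with respect to $\ell$ is evaluation at the corresponding critical point. These derivatives are distinct, so the critical values are distinct for general $\ell$.

Let $V_1$ and $V_2$ be the sets of $G\in V$ for which $g+G$ has exactly $\mu-1$, and at most $\mu-2$, distinct critical values. By Lemma \ref{lem:four} and the discussion above, $V_1$ is a smooth hypersurface whose tangent vectors are the elements of $V$ which are constant on $Z$.

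We claim that each irreducible component $T$ of $V_2$ has codimension at least $2$. As $V$ surjects onto the $2$-jets at every point, having a critical point of corank at least $2$ is a condition of codimension at least $3$. So we may assume that, at a general point $G$ of $T$, all critical points have type $A$. Along $T$ near $G$ these points do not split, and all coincidences between their values persist. In the unfolding $x^{r+1}+a_{r-1}x^{r-1}+\cdots+a_0$, the critical point stays unsplit only when $a_1=\cdots=a_{r-1}=0$. It follows that a tangent vector to $T$ is constant on $Z_t$ for each critical value $t$, where $Z_t$ is the union of the components of the critical scheme with value $t$.

Now either some $Z_t$ has a subscheme of length $3$, or two different $Z_t$ have subschemes of length $2$. By Lemma \ref{lem:four}, being constant on these subschemes imposes two independent linear conditions on $V$. This proves the claim.

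Finally, the map $\C\times V\to V$ given by $(u,G)\mapsto G+\ell_u$ is a submersion. The preimage of $V_2$ has dimension less than $\dim V$, and the preimage of $V_1$ is a manifold of dimension $\dim V$. Choose $G$ outside the projection of the first to $V$, and such that $G$ is a regular value of the projection of the second.
\end{proof}

\subsection{Constancy of the fundamental group}

Fix a large integer $M$, and let $\Ss$ be the set of semi-quasihomogeneous polynomials of our type whose monomials have weight at most $M$. It is Zariski open in a vector space, so it is connected. By finite determinacy, any singularity of our type is equivalent to a member of $\Ss$ if $M$ is large enough. The lattices $H_f$ form a local system on $\Ss$.

\begin{theorem}\label{thm:constant}
Let $f_0\in\Ss$. For all $f\in\Ss$ close to $f_0$, the natural map $Y_f\to Y_{f_0}$ is an isomorphism on fundamental groups.
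\end{theorem}
\begin{proof}
Let $g$ be the principal part of $f_0$, and choose $\ell$ and $G$ as in Lemma \ref{lem:generic}. Consider the versal unfolding
\[ F=f+\ell_u+G_\lambda+\sum b_jm_j \]
of $f_0$, where $f$ varies near $f_0$ in $\Ss$ and the $m_j$ span the Milnor algebra of $f_0$. By openness of versality, its germ at $u=\lambda=b=0$ is a versal unfolding of each nearby $f$. This gives the map in the statement. We will apply Lemma \ref{lem:equi} with $v=(f-f_0,b)$ and $W=\{b=0\}$.

So let $b=0$, and write $(u,\lambda)=\rho(u',\lambda')$ with $\rho>0$ and $|u'|^2+|\lambda'|^2=1$. Then
\[ \rho^{-N}F(\rho^wx)=\rho^{-N}f(\rho^wx)+\ell_{u'}(x)+G_{\lambda'}(x). \]
As $(f,\rho)\to(f_0,0)$, this converges uniformly on compact sets to $g+\ell_{u'}+G_{\lambda'}$. The critical points of these limits lie in a fixed ball. So, for $(f,\rho)$ near $(f_0,0)$, the rescaled function has $\mu$ critical points in this ball, counted with multiplicity, and these account for all the critical points of $F$.

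If $\lambda'=0$ then the limit is a rescaling of $g+\ell$, and so has $\mu$ distinct critical values. If $\lambda'\neq0$ then it is a rescaling of $g+G+\ell_{u'/\lambda'}$. So the limit family is good with respect to $u'$ at every point of the unit sphere. As the sphere is compact, $F$ is good with respect to $u$ for all $(f,\rho)$ near $(f_0,0)$, and it has $\mu$ distinct critical values if in addition $\lambda=0$. On the other hand, $f$ itself lies in $\Sigma$ because $\mu\geq2$. These are conditions (a) and (b) of Lemma \ref{lem:equi}.
\end{proof}

\begin{corollary}\label{cor:transport}
Parallel transport along any path in $\Ss$ takes twistable bases to twistable bases. If one member of $\Ss$ has infinitely many twistable bases, then every singularity of our type is of infinite type.
\end{corollary}
\begin{proof}
The inclusion $Y_f\subset Y_{f_0}$ is compatible with $L$ and with the bases $\delta(y,\alpha)$. So a twistable basis of $f$ is twistable for $f_0$. Conversely, given a twistable basis of $f_0$, we move the point $y$ into $Y_f$ and pull back the commuting elements $z_I$ using Theorem \ref{thm:constant}. This proves the first statement. The second follows from Proposition \ref{prop:infinite}, because $h$ has finite order.
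\end{proof}

\section{Examples of singularities of infinite type}

We can now prove the theorems from the introduction. In each case we split our singularity until a simple elliptic point appears.

\subsection{Brieskorn--Pham and simple elliptic singularities}

For $a_1,\ldots,a_n\geq2$, write $[a_1,\ldots,a_n]$ for the singularity $x_1^{a_1}+\cdots+x_n^{a_n}$.

\begin{lemma}\label{lem:bp}
Every Brieskorn--Pham singularity has a twistable basis. If $[a_1,\ldots,a_n]$ has infinitely many, then so does $[a_1',\ldots,a_n']$ whenever $a_j'\geq a_j$ for all $j$.
\end{lemma}
\begin{proof}
If $a_1\geq3$ then, replacing $x_1^{a_1}$ by $x_1^{a_1}-\ve x_1^{a_1-1}$, we see that $[a_1,\ldots,a_n]$ splits into $[a_1-1,a_2,\ldots,a_n]$ and $[2,a_2,\ldots,a_n]$. The same holds for the other variables. So both statements follow from Theorem \ref{thm:lifting} by induction, starting from the simple singularity $[2,\ldots,2]$.
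\end{proof}

\begin{proposition}\label{prop:elliptic}
Let $g$ be simple elliptic. Then $g$ has a twistable basis, and its twistable bases are permuted by a subgroup $\Gamma\subset GL(H_g)$ which is not virtually cyclic. In particular, $g$ has infinitely many twistable bases and is of infinite type.
\end{proposition}
\begin{proof}
The three simple elliptic types satisfy $2w_j<N$, and they contain $[3,3,3]$, $[4,4]$, and $[6,3]$. So $g$ has a twistable basis by Lemma \ref{lem:bp} and Corollary \ref{cor:transport}. By the same corollary, the twistable bases are permuted by the monodromy group $\Gamma$ of the local system of Milnor lattices.

Restrict this local system to the weighted homogeneous members of $\Ss$, and add a square if necessary to get three variables. Then the radical of the intersection form is rationally identified with the first homology of the elliptic curve defined by the polynomial in weighted projective space: see \cite{sai,hr}. These curves form an algebraic family with nonconstant $j$-invariant, so their monodromy group has finite index in $SL_2(\Z)$. This group is a subquotient of $\Gamma$, so $\Gamma$ is not virtually cyclic.

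Only finitely many automorphisms of $H_g$ fix a basis up to signs, so the orbits of $\Gamma$ on bases are infinite. The last statement follows from Corollary \ref{cor:transport}.
\end{proof}

\begin{theorem}\label{thm:bp}
Let $a_1,\ldots,a_n\geq3$ and let $f$ be semi-quasihomogeneous of the same type as $[a_1,\ldots,a_n]$. Then $f$ is either simple or of infinite type. So $Y_f$ is a $K(\pi,1)$ if and only if $f$ is simple.
\end{theorem}
\begin{proof}
Order the exponents increasingly. If $n=1$, or if the exponents are $(3,3)$, $(3,4)$, or $(3,5)$, then $f$ is simple and we apply Theorem \ref{thm:ll}. Otherwise the exponents are termwise at least $(3,6)$, $(4,4)$, or $(2,\ldots,2,3,3,3)$. So $[a_1,\ldots,a_n]$ has infinitely many twistable bases, by Proposition \ref{prop:elliptic} and Lemma \ref{lem:bp}. Its type satisfies $2w_j<N$, so Corollary \ref{cor:transport} applies.
\end{proof}

\subsection{Higher type $A$ singularities}

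For $d,s\geq1$, let $f^d_s$ be the function $x_1^{d+s}+\cdots+x_d^{d+s}$ on the symmetric power $\operatorname{Sym}^d\C\cong\C^d$. It is weighted homogeneous of type $(1,2,\ldots,d;d+s)$. Its Milnor algebra is the cohomology ring of the Grassmannian of $d$-planes in $\C^{d+s-1}$ \cite{gep}, so $\mu=\binom{d+s-1}{d}$. This is also the number of vertices of the quiver of $Z^d_s$.

The algebra $Z^d_s$ contains $Z^d_{s-1}$ as an idempotent subalgebra \cite[Section 4.1]{gra}. The next lemma is the geometric form of this self-similarity.

\begin{lemma}\label{lem:pascal}
If $d,s\geq2$ then $f^d_s$ splits into $f^d_{s-1}$ and a singularity stably equivalent to $f^{d-1}_s$.
\end{lemma}
\begin{proof}
Let $Q(x)=x^{d+s}-\ve x^{d+s-1}$, and consider the function $\sum Q(x_j)$ on $\operatorname{Sym}^d\C$. Near $0$ there is a coordinate on $\C$ in which $Q$ is a $(d+s-1)$th power, so the germ of our function at $(0,\ldots,0)$ is equivalent to $f^d_{s-1}$.

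The other critical point $c$ of $Q$ is nondegenerate, and $Q(c)\neq0$. Near $(0,\ldots,0,c)$ the symmetric power is isomorphic to $\operatorname{Sym}^{d-1}\C\times\C$, and our function is equivalent to $Q(c)+f^{d-1}_s+z^2$. By Pascal's rule the Milnor numbers of these two points add up to $\mu$, so there are no other critical points.
\end{proof}

\begin{theorem}\label{thm:typea}
If $d\geq2$, $s\geq3$, and $(d,s)\neq(2,3)$, then $f^d_s$ is of infinite type. Otherwise it is simple.
\end{theorem}
\begin{proof}
If $d=1$ or $s\leq2$ then the Grassmannian is a projective space, so $f^d_s$ has type $A$. The singularity $f^2_3$ has $\mu=6$, so is also simple. By Example \ref{eg:simple}, Lemma \ref{lem:pascal}, and Theorem \ref{thm:lifting}, every $f^d_s$ has a twistable basis.

The singularities $f^2_4$ and $f^3_3$ have types $(1,2;6)$ and $(1,2,3;6)$. So they are simple elliptic, and have infinitely many twistable bases. Applying Lemma \ref{lem:pascal} and Theorem \ref{thm:lifting} again, this property persists when we increase $d$ or $s$. As $h$ has finite order, Proposition \ref{prop:infinite} gives the result.
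\end{proof}

\subsection{Unimodal singularities}

By Arnold's classification \cite{agv}, a unimodal singularity is either simple elliptic, or hyperbolic, or belongs to one of $14$ exceptional families.

\begin{theorem}\label{thm:unimodal}
Every unimodal singularity is of infinite type.
\end{theorem}
\begin{proof}
The simple elliptic case is Proposition \ref{prop:elliptic}.

\emph{The hyperbolic case.} Here $f=x^p+y^q+z^r+axyz$ with $a\neq0$, $p\leq q\leq r$, and $1/p+1/q+1/r<1$. We have $\mu=p+q+r-1$. Choose $(p_0,q_0,r_0)$ among $(3,3,3)$, $(2,4,4)$, and $(2,3,6)$ which is termwise at most $(p,q,r)$, and fix a small $t\neq0$. Let
\[ Q_1(x)=p\int_0^x\xi^{p_0-1}(\xi-c_1)^{p-p_0}\,d\xi . \]
If $p=p_0$ this is just $x^p$. If $p>p_0$ then $Q_1(c_1)$ is a nonzero constant times $c_1^p$, and we choose $c_1$ so that $Q_1(c_1)=t$. Define $Q_2(y)$ and $Q_3(z)$ in the same way, and consider the small deformation
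\[ Q_1(x)+Q_2(y)+Q_3(z)+axyz \]
of $f$.

At the origin, after rescaling the variables, its principal part is $x^{p_0}+y^{q_0}+z^{r_0}+a'xyz$, where $|a'|\to\infty$ as $t\to0$. So for small $t$ the origin is a simple elliptic point $g_1$, with value $0$ and Milnor number $p_0+q_0+r_0-1$.

If $p>p_0$ then $(c_1,0,0)$ is a critical point with value $t$. At most one of the $Q_j''(0)$ is nonzero, so the Hessian in the two directions transverse to the axis is nondegenerate. Hence this point has type $A_{p-p_0}$. The same holds on the other two axes. The Milnor numbers add up to $\mu$, so $f$ splits into $g_1$ and at most three simple singularities.

Fix twistable bases of all the pieces, and apply an element $\varphi$ of the group $\Gamma$ from Proposition \ref{prop:elliptic} to the first. By Theorem \ref{thm:lifting} we obtain a weakly twistable basis $\delta^\varphi$ of $f$. Let $C\subset GL(H_{g_1})$ be the cyclic group of restrictions of those powers of $h$ which preserve $H_{g_1}$. Let $S$ be the finite group of sign changes of our basis of $H_{g_1}$. If $\delta^\varphi$ and $\delta^\psi$ lie in the same $\langle h\rangle$-orbit then $\psi\in C\varphi S$. So if the $\delta^\varphi$ met only finitely many orbits, $\Gamma$ would be covered by finitely many cosets of $C$, and would be virtually cyclic. It is not, so Proposition \ref{prop:infinite} applies.

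\emph{The exceptional case.} Each exceptional family, written in the smallest possible number of variables, is semi-quasihomogeneous with $2w_j<N$ and $\mu\leq14$. By Corollary \ref{cor:transport}, it is enough to show that its weighted homogeneous member $g$ has infinitely many twistable bases. By Theorem \ref{thm:lifting} and Proposition \ref{prop:elliptic}, this will follow if $g$ splits into one simple elliptic singularity and some simple ones.

Unfold $g$ by a monomial basis of its Milnor algebra, including $1$, so that $\dim B=\mu$. Exactly one of these monomials has weight at least $N$. Let $B_0\subset B$ be the hyperplane where its coefficient vanishes. If $p_b=t^\mu$ then $F_b$ has a single critical point \cite{gab}, so $b$ lies in the $\mu$-constant stratum. This stratum is the axis of the monomial of weight at least $N$ \cite{var}. So the germ of the map $b\mapsto p_b$ on $B_0$ is finite.

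We know that $g$ deforms to simple elliptic singularities with some Milnor number $e$, where $8\leq e<\mu$. Consider the analytic set of those $b$ for which $F_b$ has a critical point with value $0$ and Milnor number at least $e$. Such a point is unique, as $2e>\mu$. Choose an irreducible component $T$ through the origin on which this point is somewhere simple elliptic with Milnor number $e$. As simple elliptic singularities have one modulus, $\dim T=\mu-e+1$. The subset of $T$ where the Milnor number is exactly $e$ is connected, and the Milnor lattice of the point is constant on it. So the point is simple elliptic throughout this subset.

Now $b\mapsto p_b/t^e$ is a finite map germ from $T\cap B_0$, which has dimension at least $\mu-e$, to the space of monic polynomials of degree $\mu-e$. It is therefore surjective. So for small $\ve\neq0$ there is a point $b\in T$ with $p_b=t^e(t-\ve)^{\mu-e}$. The function $F_b$ has a simple elliptic point with value $0$. Its other critical points have value $\ve$, and they are simple because $\mu-e\leq6$.
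\end{proof}

\subsection{A characterization of simple singularities}

\begin{theorem}\label{thm:local}
A singularity $f$ is simple if and only if, for every $b\in B$, the complement of $\Sigma$ in a small ball around $b$ is a $K(\pi,1)$.
\end{theorem}
\begin{proof}
Suppose $f$ is simple. By Theorem \ref{thm:ll}, the local complement at $b$ is homotopy equivalent to a finite covering of the space of polynomials near $p_b$ with distinct roots. This space is a product of configuration spaces of discs, so it is aspherical.

Suppose $f$ is not simple. Then some $F_b$ has a simple elliptic point $g$. By openness of versality we can arrange that its other critical points are nondegenerate, with values distinct from each other and from that of $g$. Then the local complement at $b$ is homotopy equivalent to $Y_g$, which is not aspherical by Proposition \ref{prop:elliptic}.
\end{proof}

\end{document}
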